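\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\p}{\partial}
\newcommand{\dd}{\mathfrak d}
\newcommand{\cC}{\mathcal C}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\title[Soliton Resolution for the Schr\"odinger-Debye System]
{Soliton resolution for the focusing Schr\"odinger-Debye system in one and three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
{\normalfont\fontsize{8}{10}\selectfont {\bfseries Abstract.}
We prove soliton resolution for the focusing Schr\"odinger-Debye (SD) system. On the line, every finite-energy solution approaches, uniformly in space as $t\to+\infty$, a sum of decoupled solitons with fixed amplitudes and with velocities tending to zero. In three dimensions, every bounded radial solution approaches in the energy space the sum of a free wave and at most one soliton with a fixed profile. Without symmetry, every bounded solution resolves in $\dot H^1$ into a free wave and finitely many standing solitons. These results need no smallness, spatial decay or spectral assumption. The SD system conserves the mass and its linear Schr\"odinger part is undamped. The main point of the proof is that the relaxation of the medium controls the beating between a soliton and the rest of the wave.\par}
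\end{quote}

\section{\textbf{Introduction}}

We study the behavior for large times of the solutions to the Initial Value Problem (IVP)
\begin{equation}\label{SD0}
\begin{cases}
i\p_tu+\tfrac12\Delta u=uv,\qquad t\ge0,\quad x\in\R^d,\\
\sigma\p_tv+v=\epsilon|u|^2,\\
u(0)=u_0,\quad v(0)=v_0,
\end{cases}
\end{equation}
with $u$ complex, $v$ real, $\sigma>0$ and $\epsilon=\pm1$. This is the Schr\"odinger-Debye model for light in a medium whose nonlinear response relaxes in time $\sigma$. For $\sigma=0$ it reduces to the cubic nonlinear Schr\"odinger equation (NLS). The following results are available:
\begin{itemize}
\item local existence for smooth data, and convergence to the NLS as $\sigma\to0$, by Bid\'egaray \cite{B};
\item for $d=1$, local and global well-posedness at low regularity, by Corcho and Linares \cite{CL} and by Corcho and Matheus \cite{CM}, who reach global solutions in $H^s\times H^s$ for $-3/14<s\le0$;
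\item well-posedness in the energy space $H^1\times L^2$, local for $d=3$ and global for $d=2$, by Corcho, Oliveira and Silva \cite{COS}, and global existence for $d=3$ under a smallness condition, by Corcho and Silva \cite{CS};
\item scattering of small solutions for $d=2,3,4$, and modified scattering of small localized solutions for $d=1$, by Correia and Oliveira \cite{CO}.
\end{itemize}
In these works the behavior as $t\to\infty$ is described only for small data. Our aim is to describe large solutions in the focusing case $\epsilon=-1$.

We replace $u$ by $\sqrt\sigma\,u(\sigma t,\sqrt{\sigma/2}\,x)$ and put $n=-\sigma v(\sigma t,\sqrt{\sigma/2}\,x)$. For every $\sigma>0$ the focusing system becomes
\begin{equation}\label{SD}
i\p_tu+\Delta u+nu=0,\qquad \p_tn+n=|u|^2,\qquad (u,n)(0)=(u_0,n_0).
\end{equation}
The mass $M=\int|u|^2$ is conserved, and the energy decreases (see \cite{COS}):
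\begin{equation}\label{energy}
E=\int\Big(|\nabla u|^2-n|u|^2+\tfrac12n^2\Big)=\int\Big(|\nabla u|^2-\tfrac12|u|^4+\tfrac12n_t^2\Big),\qquad E'=-\int n_t^2 .
\end{equation}
A \emph{bound state} of frequency $\omega>0$ is a nonzero complex solution $Q\in H^1(\R^d)$ of
$$\Delta Q-\omega Q+|Q|^2Q=0.$$
It gives the standing soliton $(e^{i\omega t}Q,|Q|^2)$ of \eqref{SD}. For $d=1$ the bound states are, up to phase and translation,
$$Q_\kappa(x)=\sqrt2\,\kappa\operatorname{sech}(\kappa x),\qquad \omega=\kappa^2,\qquad \int Q_\kappa^2=4\kappa .$$

We write $\|\cdot\|_p$ for the norm of $L^p(\R^d)$, $(f,g)=\int f\bar g$ and $\langle s\rangle=1+|s|$. A solution is called \emph{bounded} if it exists for all $t\ge0$ and is bounded in $H^1\times L^2$. Our first theorem covers all finite-energy data on the line.

\begin{theorem}\label{T1}
Let $d=1$ and $(u_0,n_0)\in H^1(\R)\times L^2(\R)$. The solution of \eqref{SD} is bounded. There are finitely or countably many numbers $\kappa_1\ge\kappa_2\ge\dots>0$ (possibly none), with $4\sum_j\kappa_j\le M$, and real $C^1$ functions $x_j(t),\theta_j(t)$ such that, as $t\to+\infty$,
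\begin{enumerate}
\item[(i)] $\displaystyle\Big\|u(t)-\sum_je^{i\theta_j(t)}Q_{\kappa_j}(\cdot-x_j(t))\Big\|_\infty+\Big\|n(t)-\sum_jQ^2_{\kappa_j}(\cdot-x_j(t))\Big\|_2\to0$;
\item[(ii)] $\dot x_j(t)\to0$, $\dot\theta_j(t)\to\kappa_j^2$, and $|x_i(t)-x_j(t)|\to\infty$ for $i\ne j$.
\end{enumerate}
If $E(0)<0$, there is at least one soliton, and $\kappa_1^2\ge3|E(0)|/M$.
\end{theorem}

On the line the remainder cannot be expected to be a free wave, because the nonlinearity is of long range \cite{CO}. In three dimensions we do identify it.

\begin{theorem}\label{T2}
Let $d=3$ and let $(u,n)$ be a bounded radial solution of \eqref{SD}. There are $u_+\in H^1(\R^3)$, a function $Q$ which is either zero or a real radial bound state, and a real $C^1$ function $\theta(t)$ such that
$$\|u(t)-e^{i\theta(t)}Q-e^{it\Delta}u_+\|_{H^1}+\|n(t)-Q^2\|_2\to0\qquad(t\to+\infty).$$
If $Q\neq0$, then $\dot\theta(t)$ tends to the frequency of $Q$.
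\end{theorem}

\begin{theorem}\label{T3}
Let $d=3$ and let $(u,n)$ be any bounded solution of \eqref{SD}. There is $u_+\in H^1(\R^3)$ with the following property. Every sequence $t_k\to+\infty$ has a subsequence for which there are finitely many bound states $Q^j$ (possibly none) and points $y_k^j$, with $|y^i_k-y^j_k|\to\infty$ for $i\ne j$, such that
$$\Big\|u(t_k)-\sum_jQ^j(\cdot-y_k^j)-e^{it_k\Delta}u_+\Big\|_{\dot H^1}+\Big\|n(t_k)-\sum_j|Q^j|^2(\cdot-y_k^j)\Big\|_2\to0 .$$
If for each bound state $Q$ arising in this way the equation $\Delta f+|Q|^2f=0$ has no nonzero solution in $L^6$, then $\dot H^1$ can be replaced by $H^1$.
\end{theorem}

For $d=3$ bound states have positive energy, so Theorem \ref{T3} shows that solutions of negative energy are not bounded. Thus boundedness has to be assumed. Theorem \ref{T3} holds along every sequence of times, but we do not prove that the profiles are independent of the sequence. For the nonradial quintic wave equation such independence is false \cite{CHS}. We also do not decide whether infinitely many solitons can occur in Theorem \ref{T1}.

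We know of no earlier soliton resolution theorem for \eqref{SD0}. Theorems of this kind have been proved for integrable equations, such as the one-dimensional NLS with generic localized data \cite{BJM}, and for energy-critical waves \cite{DKM}. For non-integrable NLS, Tao \cite{T1,T2} separated a free wave from a part that is weakly bound or compact; see \cite{J} for recent progress. The closest results concern the damped Klein-Gordon equation. There Feireisl \cite{F} obtained a decomposition along sequences of times, and convergence for all times was proved by Burq, Raugel and Schlag \cite{BRS} for radial solutions and by C\^ote, Martel and Yuan \cite{CMY} on the line.

Our starting point, Proposition \ref{seq}, follows the scheme of \cite{F}: a Lyapunov function combined with concentration compactness. The rest requires other arguments, for three reasons. The radiation is not damped, and keeps its mass. The solitons form continuous families, along which the solution could drift forever. Finally, the dissipation sees only the modulus of $u$.

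We therefore decompose $u$ according to its frequencies \emph{in time}. If $U$ is the part of $u$ oscillating at the frequency of a soliton and $z$ is the rest, then the beat $\re(\bar Uz)$ makes $|u|^2$ oscillate, and so it dissipates energy. We show that this forces $z$ to be square integrable in time near the soliton. The exchange of mass between $U$ and $z$ is then a product of two square integrable functions, and the drift stops. Time frequencies were used to prove attraction to solitons by A.~I. and A.~A. Komech \cite{KK}, and observation inequalities were used for weakly damped waves in \cite{BRS2}. In Theorem \ref{T3} we also adapt to slowly varying potentials the idea of deriving Strichartz estimates from resolvent bounds \cite{RoS}.

Section \ref{S2} contains the calculus in time frequency and the decomposition along sequences. The local decay estimate is proved in Section \ref{S3}. Theorem \ref{T1} is proved in Section \ref{S4}, and Theorems \ref{T2} and \ref{T3} in Section \ref{S5}.

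We close with a comment on the limit $\sigma\to0$. It was observed in \cite{CM} that SD and NLS behave differently at low regularity. Theorem \ref{T1} shows that they also differ for smooth data and large times. The focusing NLS on the line has travelling solitons and breathers. For any $\sigma>0$, however small, neither can occur in the asymptotics of a solution of \eqref{SD0}.

\section{\textbf{Preliminary Estimates}}\label{S2}

Throughout the paper $d=1$ or $d=3$.

\begin{lemma}\label{cauchy}
The IVP \eqref{SD} has a unique maximal solution in $C([0,T_+);H^1\times L^2)$. It conserves $M$ and satisfies \eqref{energy}. For $d=1$ it is bounded. For a bounded solution, $\|n_t(t)\|_2$ belongs to $L^2(0,\infty)$ and tends to zero.
\end{lemma}

\begin{proof}
For real $n\in C^1([0,T];L^2)$, the linear equation $iu_t+\Delta u+nu=0$ has a unitary propagator preserving $H^2$, by Kato's theorem \cite[Theorem X.70]{RS}. Its $H^2$ solutions satisfy
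$$\frac d{dt}\int(|\nabla u|^2-n|u|^2)=-\int n_t|u|^2 .$$
By Gronwall's lemma and density, the propagator preserves $H^1$ and the identity persists. This gives the mass and energy laws.

For $d=3$, local existence and uniqueness are in \cite[Theorem 2.1]{COS}. For $d=1$, solve the second equation for $n$ and then the linear equation for $u$. Since $H^1\subset L^\infty$, for small $T$ this map is a contraction on a ball of $L^\infty([0,T];H^1)$ with the metric of $C([0,T];L^2)$. The inequality $\|u\|_4^4\lesssim\|u\|_2^3\|u_x\|_2$ and \eqref{energy} bound $\|u_x\|_2$ and $\|n_t\|_2$, hence $\|n\|_2$.

For a bounded solution $E$ is bounded below, so $n_t\in L^2((0,\infty);L^2)$. Also $u_t$ is bounded in $H^{-1}$, so $u$ is uniformly continuous in $L^4$. Thus $n_t=|u|^2-n$ is uniformly continuous in $L^2$, and tends to zero.
\end{proof}

From now on $(u,n)$ is a fixed bounded solution, on which constants may depend. Put $A(t)=\Delta+n(t)$. For $t<0$ set $n(t)=n_0$ and $u(t)=e^{itA(0)}u_0$, so that
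$$D_tu=A(t)u\quad\text{on }\R,\qquad D_t=-i\p_t .$$
We have $\|fg\|_{H^{-1}}\lesssim\|f\|_2\|g\|_{H^1}$, and there is $C_0\ge1$ such that $((C_0-A(t))f,f)\sim\|f\|_{H^1}^2$ uniformly in $t$. Hence the spectrum of $A(t)$ lies in $(-\infty,C_0)$, and $e^{isA(t)}$ is uniformly bounded on $H^{\pm1}$.

Let $V(t)=\int_0^te^{s-t}|u(s)|^2ds=n(t)-e^{-t}n_0$ for $t\ge0$, and $V(t)=0$ for $t<0$. Then $V\geq0$ is bounded in $L^1\cap L^3$, and also in $H^1$ if $d=1$. We measure errors by the maximal function
$$\dd(t)=\sup_{s>0}\frac1s\int_{[t-s,t+s]\cap(0,\infty)}\big(\|n_t(t')\|_2+e^{-t'}\big)\,dt' .$$
It belongs to $L^2(\R)\cap L^\infty(\R)$ and tends to zero as $t\to+\infty$. Moreover,
\begin{equation}\label{slow}
\begin{aligned}
\|n(t+s)-n(t)\|_2+\|V(t+s)-V(t)\|_2&\lesssim|s|\,\dd(t)&&(t,s\in\R),\\
\|n_t\|_2+\|V_t\|_2+\|n-V\|_2+\||u|^2-V\|_2&\lesssim\dd(t)&&(t>0).
\end{aligned}
\end{equation}

The \emph{frequencies} of a bounded function of $t$ are the support of its Fourier transform. For $\chi\in C_c^\infty(\R)$ we have $\chi(D_t)f=k*f$, where the \emph{kernel} $k$ is given by $\chi(\tau)=\int k(s)e^{-i\tau s}ds$. We set
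\begin{equation}\label{comm}
\cC_\chi f=n\,\chi(D_t)f-\chi(D_t)(nf)=\int k(s)\big(n(t)-n(t-s)\big)f(t-s)\,ds .
\end{equation}
We also fix a smooth function $m(\tau)$ that vanishes for $\tau\le C_0$ and equals $1$ for $\tau\ge2C_0$.

\begin{lemma}\label{calc}
Let $\chi\in C_c^\infty(\R)$, and let $p=2$ if $d=1$ and $p=6/5$ if $d=3$. For all $t\in\R$,
\begin{enumerate}
\item[(a)] $(i\p_t+A)\chi(D_t)u=\cC_\chi u$ and $\|\cC_\chi u(t)\|_p\lesssim\dd(t)\int|sk(s)|ds$;
\item[(b)] $\|\chi(D_t)u(t)-\chi(A(t))u(t)\|_{H^1}\lesssim_\chi\dd(t)$;
\item[(c)] $\|m(D_t)u(t)\|_{H^1}\lesssim\dd(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{slow} and \eqref{comm}. Let $e_\chi$ be the difference in (b). Duhamel's formula gives
$$\|u(t-s)-e^{-isA(t)}u(t)\|_{H^{-1}}\lesssim s^2\dd(t),$$
so $\|e_\chi\|_{H^{-1}}\lesssim\dd(t)\int s^2|k|$. By (a), $(C_0-A)e_\chi=e_{(C_0-\tau)\chi}-\cC_\chi u$. Hence
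$$\|e_\chi\|_{H^1}\lesssim\dd(t)\int\big(s^2|k|+s^2|k'|+|sk|\big)ds,$$
which proves (b). For (c), write $m=\sum_{j\ge0}\chi(2^{-j}\cdot)$ with $\chi=m-m(\cdot/2)$. Each term vanishes on the spectrum of $A(t)$, and for the $j$-th term the last integral is $O(2^{-j})$.
\end{proof}

Below, $I$ always denotes a compact interval in $(0,\infty)$. A function $g:\R\to X$, which may depend on $I$, is called \emph{controlled} in $X$ if
$$\|g\|_{L^\infty(\R;X)}+\|g\|_{L^2(I;X)}\le C,\qquad\text{with $C$ independent of $I$.}$$
A bounded function that is $O(\dd)$ on $I$ is controlled. The translate by $s$ of a controlled function has $L^2(I;X)$ norm $O(\langle s\rangle^{1/2})$. So convolution with a rapidly decreasing kernel preserves controlled functions.

\begin{lemma}\label{mult}
Let $X$ be a Hilbert space and let $h$ be a smooth function with $h'\in C_c^\infty(\R)$. Then
$$\|h(D_t)g\|_{L^2(I;X)}\le\|h\|_\infty\|g\|_{L^2(I;X)}+C_h\|g\|_{L^\infty(\R;X)} .$$
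\end{lemma}

\begin{proof}
Apply Plancherel's theorem to the restriction of $g$ to the $1$-neighborhood of $I$. The kernel of $h(D_t)$ is $O(s^{-2})$ for $|s|\ge1$. So the remaining part of $g$ contributes $O(\langle\dist(t,\p I)\rangle^{-1}\|g\|_{L^\infty})$ at $t\in I$.
\end{proof}

We recall some standard facts on bound states \cite[Chapter 8]{C}. They are smooth and decay exponentially. The Pohozaev identities exclude nonzero $H^1$ solutions with $\omega\le0$. For $d=3$ they read $\|\nabla Q\|_2^2=3\omega\|Q\|_2^2$ and $\|Q\|_4^4=4\omega\|Q\|_2^2$, and the Gagliardo-Nirenberg inequality then gives $\omega^{1/2}\|Q\|_2^2\gtrsim1$. Consequently,
\begin{equation}\label{range}
\text{for $d=3$, if $\|Q\|_{H^1}\lesssim1$ then $\omega\sim1$ and $\|Q\|_2\sim\|Q\|_4\sim1$.}
\end{equation}

\begin{lemma}\label{rigid}
Let $U\in L^\infty(\R;H^1)$ be a nonzero solution of $iU_t+\Delta U+PU=0$, where $P=|U|^2$ does not depend on $t$. Then $U=e^{i\omega t}Q$ for a bound state $Q$ of frequency $\omega$.
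\end{lemma}

\begin{proof}
We have $U(t)=e^{it(\Delta+P)}U(0)$, and no mass escapes to infinity. By the RAGE theorem \cite[Theorem XI.115]{RS}, $U=\sum_\lambda e^{i\lambda t}\phi_\lambda$, where the $\phi_\lambda$ are nonzero eigenfunctions of $\Delta+P$ with distinct eigenvalues. We must show that there is only one term.

Let $d=1$. The current $\im(\bar UU_x)$ is integrable and, by the continuity equation, constant in $x$. So it vanishes. On an interval where $P>0$, each $U(t)$ is then a multiple of $\sqrt P$, and hence so is each $\phi_\lambda$. An eigenfunction cannot vanish on an interval, so all the eigenvalues coincide.

Let $d=3$. Since $P\in L^{3/2}$, the operator $\Delta+P$ has finitely many positive eigenvalues \cite[Theorem XIII.12]{RS} and no negative ones \cite{IJ}. So the sum is finite. If its extreme frequencies $\lambda<\lambda'$ were distinct, the highest Fourier coefficient of $|U|^2$ would give $\phi_{\lambda'}\bar\phi_\lambda=0$. Both functions are continuous, so one would vanish on an open set. This contradicts unique continuation for potentials in $L^{3/2}$ \cite{JK}.
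\end{proof}

\begin{proposition}\label{seq}
Every sequence $t_k\to+\infty$ has a subsequence for which there are at most countably many bound states $Q^j$, of frequencies $\omega_j$, and points $y_k^j$, with $|y_k^i-y_k^j|\to\infty$ for $i\neq j$, such that:
\begin{enumerate}
\item[(a)] for every $s\in\R$, $u(t_k+s,\cdot+y_k^j)\rightharpoonup e^{i\omega_js}Q^j$ in $H^1$, and
$$\lim_{N\to\infty}\limsup_{k\to\infty}\Big\|u(t_k+s)-\sum_{j\le N}e^{i\omega_js}Q^j(\cdot-y_k^j)\Big\|_4=0;$$
\item[(b)] $n(t_k)-\sum_j|Q^j|^2(\cdot-y_k^j)\to0$ in $L^2$;
\item[(c)] $\chi(D_t)u(t_k)-\sum_j\chi(\omega_j)Q^j(\cdot-y_k^j)\to0$ in $H^1$, for every $\chi\in C_c^\infty(0,\infty)$.
\end{enumerate}
Moreover $\sum_j\|Q^j\|_2^2\le M$ and $\sum_j\|\nabla Q^j\|_2^2\le\liminf_k\|\nabla u(t_k)\|_2^2$. For $d=3$ the number of profiles is finite.
\end{proposition}

\begin{proof}
The profile decomposition of bounded sequences in $H^1$ \cite[Proposition 3.1]{HK} gives nonzero profiles and points satisfying (a) at $s=0$ and the two inequalities. Along a further subsequence, $u(t_k+s,\cdot+y_k^j)$ converges in $C_{\rm loc}(\R;L^4_{\rm loc})$ for each $j$. By \eqref{slow}, $|u(t_k+s)|^2-n(t_k)\to0$ in $L^2$ for each $s$. So Lemma \ref{rigid} applies to the limits. For the same reason $|u(t_k+s)|$ is as small as $|u(t_k)|$ in $L^4$ away from the points $y_k^j$. This proves (a) and (b). Finiteness for $d=3$ follows from \eqref{range}. For $d=1$ the series in (b) converges absolutely, since the masses $4\sqrt{\omega_j}$ are summable.

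By (a) and (b), for each $s$,
$$(nu)(t_k+s)-\sum_je^{i\omega_js}(|Q^j|^2Q^j)(\cdot-y_k^j)\to0\quad\text{in }L^{4/3}\subset H^{-1},$$
and this difference is uniformly bounded. Now $\chi(D_t)u=\chi(D_t)(D_t-\Delta)^{-1}(nu)$. As $\supp\chi\subset(0,\infty)$, this operator is a convolution in time with an integrable kernel taking values in $\mathcal L(H^{-1},H^1)$. It maps $e^{i\omega_js}|Q^j|^2Q^j$ to $\chi(\omega_j)e^{i\omega_js}Q^j$. Dominated convergence gives (c).
\end{proof}

\section{\textbf{Local Decay Estimate near a Soliton}}\label{S3}

This section shows that the dissipation controls the part of the wave that does not oscillate with the soliton. The estimate involves one space variable $y$, in a compact interval $J$. It will be used both on the line and for radial solutions.

Given $\omega\in\R$ and $\delta>0$, fix $\chi_1,\chi_2\in C_c^\infty(\R)$ with
\begin{align*}
&\chi_1=1\ \text{ for }|\tau-\omega|\le\delta,&&\supp\chi_1\subset\{|\tau-\omega|\le2\delta\},\\
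&\chi_2=1\ \text{ for }|\tau-\omega|\le8\delta,&&\supp\chi_2\subset\{|\tau-\omega|\le9\delta\}.
\end{align*}

\begin{proposition}\label{obs}
Let $\psi:\R\to H^1(J)$ be bounded, let $\nu$ be real and bounded on $\R\times J$, and let $\varrho\in L^\infty(J)$, all with bounds independent of $I$. Put $U=\chi_1(D_t)\psi$ and $z=(1-\chi_2)(D_t)\psi$. Assume that
\begin{equation}\label{H1}
i\psi_t+\psi_{yy}+\nu\psi,\qquad\nu_t,\qquad|\psi|^2-\varrho\nu,\qquad(\chi_2-\chi_1)(D_t)\psi,\qquad m(D_t)\psi
\end{equation}
are controlled in $L^2(J)$. Then $U$ is bounded in $H^2(J)$. Furthermore, for every $c_0>0$ there is $\eta>0$, independent of $I$, such that if
\begin{equation}\label{H2}
|U|\ge c_0\quad\text{and}\quad|z|+|\im(U_y/U)|\le\eta\qquad\text{on }I\times J,
\end{equation}
then $z$ is controlled in $L^2(J)$.
\end{proposition}

\begin{proof}
Write $\|\cdot\|_I$ for the norm of $L^2(I\times J)$. The implied constants below do not depend on $I$ or on $\eta\le1$. Since $\nu_t$ is controlled, so is the commutator \eqref{comm} with $\nu,\psi$ in place of $n,f$. Hence $U$ and $z$ both solve $if_t+f_{yy}+\nu f=F$ with a controlled $F$. As $U_t$ is bounded in $L^2(J)$, it follows that $U$ is bounded in $H^2(J)$.

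Let $b=\bar Uz=\alpha+i\beta$, with $\alpha,\beta$ real, and let $W=\bar U_yz$. The potential cancels in the equation for $b$:
\begin{equation}\label{beq}
ib_t+b_{yy}-2W_y=G,\qquad G\text{ controlled in }L^2(J).
\end{equation}
On $I\times J$ we have $W=(\bar U_y/\bar U)b$. Therefore, by \eqref{H2},
\begin{equation}\label{W}
|z|+|W|\lesssim|b|,\qquad|\re W|\lesssim|\alpha|+\eta|b|\qquad\text{on }I\times J .
\end{equation}
It suffices to prove $\|b\|_I\lesssim1$. We use Lemma \ref{mult} repeatedly.

\smallskip
\noindent\textbf{Step 1: the real part.} The frequencies of $b$ satisfy $|\tau|\ge6\delta$, and those of $|U|^2$ satisfy $|\tau|\le4\delta$. Let $h_0$ be smooth, zero near $[-4\delta,4\delta]$, and equal to $1$ for $|\tau|\ge5\delta$. Then
$$2\alpha=h_0(D_t)\big(|U+z|^2-|z|^2\big).$$
By \eqref{H1}, $|U+z|^2-\varrho\nu$ is controlled. So is $h_0(D_t)\nu=\int k(s)(\nu(t)-\nu(t-s))ds$, where $k$ is the kernel of $1-h_0$. Finally $|z|^2\lesssim\eta|b|$ on $I\times J$. Thus
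\begin{equation}\label{alpha}
\|\alpha\|_I\lesssim1+\eta\|b\|_I .
\end{equation}

\smallskip
\noindent\textbf{Step 2: high frequencies.} Write $1=h+h_++h_-$, where $h\in C_c^\infty$ is real and even, $h_+$ is smooth and supported in $[\Lambda,\infty)$, and $h_-(\tau)=h_+(-\tau)$. Let $b_\pm=h_\pm(D_t)b$. If $\Lambda$ is fixed large enough, then $b_+=h_+(D_t)\big(\bar U\,m(D_t)\psi\big)$, so that $\|b_+\|_I\lesssim1$. Since $2h_-(D_t)\alpha=b_-+\overline{b_+}$, we get
\begin{equation}\label{high}
\|b_+\|_I+\|b_-\|_I\lesssim1+\|\alpha\|_I .
\end{equation}

\smallskip
\noindent\textbf{Step 3: bounded frequencies.} Let $b_0=h(D_t)b$. The real part of \eqref{beq} is
$$\beta_t=\alpha_{yy}-2(\re W)_y-\re G .$$
Apply the multiplier $hh_0/(i\tau)\in C_c^\infty$. On the left we obtain $h(D_t)\beta$. By \eqref{W},
\begin{equation}\label{weak}
\|b_0\|_{L^2(I;H^{-2}(J))}\lesssim1+\|\alpha\|_I+\eta\|b\|_I .
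\end{equation}
Next, if $f_{yy}=g_0+\p_yg_1$ on $J$, integration shows that $\|f\|_{H^1(J)}$ is bounded by the $L^2(J)$ norms of $f,g_0,g_1$. Applying $h(D_t)$ to \eqref{beq}, we deduce
\begin{equation}\label{strong}
\|b_0\|_{L^2(I;H^1(J))}\lesssim1+\|b\|_I .
\end{equation}
The embedding $H^1(J)\subset L^2(J)$ is compact, so $\|f\|_{L^2}\le\vartheta\|f\|_{H^1}+C_\vartheta\|f\|_{H^{-2}}$ for every $\vartheta>0$. Together with \eqref{alpha}--\eqref{strong}, this gives
$$\|b\|_I\le C'_\vartheta+(C\vartheta+C'_\vartheta\eta)\|b\|_I .$$
The left side is finite because $I$ is compact. We conclude by choosing first $\vartheta$ and then $\eta$ small.
\end{proof}

\section{\textbf{Soliton Resolution in the One-Dimensional Case}}\label{S4}

Here $d=1$. Let $\lambda_1(t)\ge\lambda_2(t)\ge\dots$ be the positive eigenvalues of $A(t)$, completed by zeros. By the min-max principle they depend continuously on the potential in $L^2$, and hence on $t$.

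The operator $\p_x^2+Q_\kappa^2$ has exactly one positive eigenvalue, namely $\kappa^2$. By the usual localization with a partition of unity, the positive eigenvalues of finitely many wells that move apart converge to those of their direct sum. So, if the frequencies in Proposition \ref{seq} are arranged in decreasing order and completed by zeros, part (b) gives
\begin{equation}\label{eig}
\lambda_j(t_k)\to\omega_j\quad\text{for every }j,\qquad 4\sum_j\sqrt{\omega_j}\le M .
\end{equation}
Let $\Omega$ be the set of limit points of $(\lambda_j(t))_{j\ge1}$ as $t\to+\infty$, in the product topology. It is compact. We must show that it is a single point.

\subsection{A weighted estimate}
The following lemma carries information from the core of a soliton to the whole line. It needs no smallness of the potential, so the other solitons do no harm.

\begin{lemma}\label{ode}
Let $0<\gamma_0<\gamma$, and let $\nu$ be real with $\|\nu\|_1,\|\nu\|_\infty\le B$. Suppose that $\tau\le\gamma_0^2$ or $\tau\ge B+\gamma^2+1$. If $f\in H^1(\R)$ and $f''+(\nu-\tau)f=g\in L^2$, then
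$$\|e^{-\gamma|y|}f\|_2\le C(\gamma_0,\gamma,B)\big(\|f\|_{L^2(-1,1)}+\|e^{-\gamma|y|}g\|_2\big).$$
\end{lemma}

\begin{proof}
For $\tau\ge B+\gamma^2+1$, multiply by $e^{-2\gamma|y|}\bar f$, integrate by parts, and use $2\gamma|ff'|\le|f'|^2+\gamma^2|f|^2$.

For $\tau\le\gamma_0^2$, let $a=\max\{\gamma_0,|\tau|^{1/2}\}$ and $N=(|f|^2+a^{-2}|f'|^2)^{1/2}$. Since $|a+\tau/a|\le2\gamma_0$, differentiation gives
$$|N'|\le\Big(\gamma_0+\frac{|\nu|}{2\gamma_0}\Big)N+\frac{|g|}{\gamma_0}.$$
Gronwall's lemma and Young's inequality yield $\|e^{-\gamma|y|}N\|_2\lesssim\min_{[-1,1]}N+\|e^{-\gamma|y|}g\|_2$. For the norms of $L^2(-1,1)$ we have $\|f'\|\lesssim a\|f\|+a^{-1}\|f''\|$ and $\|f''\|\lesssim a^2\|f\|+\|g\|$. Hence $\min_{[-1,1]}N\lesssim\|f\|+\|g\|$.
\end{proof}

\subsection{Almost conservation of the mass of the largest solitons}

\begin{proposition}\label{almost}
Let $\lambda^*\in\Omega$ and suppose that $\lambda_K^*>\lambda_{K+1}^*$. There is $\delta>0$ with the following property. If
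\begin{equation}\label{boot}
|\lambda_j(t)-\lambda_j^*|\le\delta/2\quad(j\le K),\qquad\lambda_{K+1}(t)\le\lambda^*_{K+1}+\delta
\end{equation}
for all $t\in I$, then the oscillation of $\sum_{j\le K}\sqrt{\lambda_j(t)}$ on $I$ is $o(1)$ as $\min I\to\infty$, uniformly in the length of $I$.
\end{proposition}

\begin{proof}
Let $\ell=\lambda_{K+1}^*$. Fix $\gamma>0$ and $0<\delta<1$ such that $\ell+10\delta<\gamma^2<\lambda_K^*-10\delta$, and such that the distinct values among $\lambda_1^*,\dots,\lambda_K^*$ are more than $20\delta$ apart. Let $B$ bound $\|V(t)\|_1$ and $\|V(t)\|_\infty$, and let $L=C_0+B+\gamma^2+1$. Choose $\chi\in C_c^\infty(\ell+2\delta,\infty)$ equal to $1$ on $[\ell+3\delta,L+1]$, and set
$$u_b=\chi(D_t)u,\qquad w=u-u_b .$$
Throughout the proof $\min I$ is large.

\smallskip
\noindent\textbf{Step 1: the centers.} By \eqref{eig}, along any sequence of times tending to infinity and satisfying \eqref{boot}, exactly $K$ profiles have frequency above $\gamma^2$. The others have frequency at most $\ell+\delta$. Proposition \ref{seq}(b) holds also for $V$, and then uniformly in $x$, because $V$ is bounded in $H^1$.

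Fix a nonzero odd $\varphi\in C_c^\infty(\R)$ with $\varphi\ge0$ on $(0,\infty)$. The function $y\mapsto\int Q_\kappa^2(x)\varphi(x-y)dx$ vanishes only at $y=0$, where its derivative is nonzero. Also $\max Q_\kappa^2=2\kappa^2$. Hence, for $t\in I$, the conditions
$$V(t,y)>2\gamma^2,\qquad\int V(t,x)\varphi(x-y)\,dx=0$$
define exactly $K$ points, each within $o(1)$ of the center of one of these $K$ solitons. By the implicit function theorem they form $C^1$ curves $x_1,\dots,x_K$ with $|\dot x_j|\lesssim\|V_t\|_2$. The frequency of the $j$-th soliton is $V(t,x_j(t))/2+o(1)$. By continuity we can label the curves so that it stays within $\delta/2+o(1)$ of $\lambda_j^*$. Extend $x_j$ by constants outside $I$. Then
\begin{equation}\label{speed}
|x_j(t+s)-x_j(t)|\lesssim|s|\,\dd(t)\qquad(t,s\in\R).
\end{equation}

\smallskip
\noindent\textbf{Step 2: decay at the cores.} Fix $j\le K$. We apply Proposition \ref{obs} with $J=[-1,1]$, $\omega=\lambda_j^*$, $\varrho=1$ and
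$$\psi(t,y)=u(t,y+x_j(t)),\qquad\nu(t,y)=V(t,y+x_j(t)).$$
The first three functions in \eqref{H1} are translates of
$$i\dot x_ju_x+(V-n)u,\qquad V_t+\dot x_jV_x,\qquad|u|^2-V,$$
so they are controlled in $L^2(\R)$. For any $h\in C_c^\infty$ with kernel $k$, \eqref{speed} gives
\begin{equation}\label{frame}
\big\|h(D_t)\psi(t)-(h(D_t)u)(t,\cdot+x_j(t))\big\|_2\lesssim\dd(t)\int|sk(s)|ds .
\end{equation}
By dyadic summation, the same difference for $h=m$ is $O(\dd(t))$. For $t\in I$ we have $(\chi_2-\chi_1)(A(t))=0$ by \eqref{boot}. So Lemma \ref{calc}(b),(c) controls the last two functions in \eqref{H1}.

To check \eqref{H2}, take times $t_k$ in such intervals $I_k$, with $\min I_k\to\infty$. By Proposition \ref{seq}(a) and \eqref{speed}, along a subsequence $\psi(t_k+s)\to e^{i\kappa^2s+i\theta}Q_\kappa$ uniformly on $J$ for every $s$, where $|\kappa^2-\omega|\le\delta/2$. Thus $z(t_k)\to0$ and $U(t_k)\to e^{i\theta}Q_\kappa$ uniformly on $J$. The latter convergence holds in $C^1(J)$, since $U$ is bounded in $H^2(J)$. As $Q_\kappa$ is positive, \eqref{H2} holds once $\min I$ is large.

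Hence $z$ is controlled in $L^2(J)$. The same is true of
$$\tilde w=(1-\chi)(D_t)\psi=(1-\chi)(D_t)z .$$

\smallskip
\noindent\textbf{Step 3: weighted decay.} We claim that $\mathsf w(t)=\|e^{-\gamma|y|}\tilde w(t)\|_2$ is controlled. As in the proof of Proposition \ref{obs}, we have $(\p_y^2+\nu-D_t)\tilde w=F$ with $F$ controlled in $L^2(\R)$.

Take a Schwartz function $\zeta$ with $\|\zeta\|_2=1$ and $\supp\hat\zeta\subset[-1,1]$. For $0<\mu\le\delta$ put $\zeta_{t_0}(t)=\mu^{1/2}\zeta(\mu(t-t_0))$. Then
$$(\p_y^2+\nu(t_0)-D_t)(\zeta_{t_0}\tilde w)=\zeta_{t_0}F+\zeta_{t_0}(\nu(t_0)-\nu(t))\tilde w+i\zeta_{t_0}'\tilde w .$$
The frequencies of $\zeta_{t_0}\tilde w$ satisfy $\tau\le\ell+4\delta$ or $\tau\ge L$. We take the Fourier transform in $t$ and apply Lemma \ref{ode} with $\gamma_0^2=\ell+4\delta$. Since $\|\nu(t)-\nu(t_0)\|_2\lesssim|t-t_0|\dd(t_0)$, Plancherel's theorem gives
$$\int|\zeta_{t_0}|^2\mathsf w^2dt\lesssim\int|\zeta_{t_0}|^2\Big(\|\tilde w\|_{L^2(J)}^2+\|F\|_2^2+|t-t_0|^2\dd(t_0)^2\Big)dt+\int|\zeta_{t_0}'|^2\mathsf w^2dt,$$
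with a constant independent of $\mu$. Now integrate over $t_0\in I$. For a bounded $g$ and a rapidly decreasing $k\ge0$,
$$\int_I\int k(t-t_0)g(t)\,dt\,dt_0=\|k\|_1\int_Ig+O\Big(\|g\|_\infty\int|s|k(s)ds\Big).$$
We obtain $\int_I\mathsf w^2\le C_\mu+C\mu^2\int_I\mathsf w^2$, and the claim follows for small $\mu$. By \eqref{frame},
\begin{equation}\label{wj}
\mathsf w_j(t):=\|e^{-\gamma|x-x_j(t)|}w(t)\|_2\quad\text{is controlled for each }j\le K .
\end{equation}

\smallskip
\noindent\textbf{Step 4: localization of $u_b$.} Let $t\in I$ and $\rho(x)=\min_{j\le K}|x-x_j(t)|$. Let $\phi$ be a normalized eigenfunction of $A(t)$ for one of the $K$ largest eigenvalues. This eigenvalue exceeds $\gamma^2+9\delta$, so $e^{\gamma\rho}\phi$ is bounded by the usual exponential decay of eigenfunctions. We claim that the bound is uniform.

Otherwise there are $t_k\to\infty$ and eigenfunctions $\phi_k$ with $\sup e^{\gamma\rho}|\phi_k|\to\infty$. Choose $y_k$ where half of this supremum is attained. Then $\rho(y_k)\to\infty$, because the $\phi_k$ are uniformly bounded. The functions $\phi_k(\cdot+y_k)/\phi_k(y_k)$ are bounded by $2e^{\gamma|y|}$. A subsequence converges locally to a solution of
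$$f''+Pf=\lambda f,\qquad f(0)=1,\qquad|f|\le2e^{\gamma|y|},\qquad\lambda>\gamma^2 .$$
By Step 1, $P$ is zero or a translate of $Q_\kappa^2$ with $\kappa^2<\gamma^2$. Since $\gamma<\sqrt\lambda$, the function $f$ must decay at both ends. Then $\lambda$ is an eigenvalue of $\p_y^2+P$, which is impossible.

For $t\in I$, $\chi(A(t))$ is the projection on these $K$ eigenfunctions. Lemma \ref{calc}(b) therefore gives
\begin{equation}\label{ub}
|u_b(t,x)|\lesssim\sum_{j\le K}e^{-\gamma|x-x_j(t)|}+e(t,x),\qquad\|e(t)\|_2\lesssim\dd(t),\qquad t\in I .
\end{equation}

\smallskip
\noindent\textbf{Step 5: the exchange of mass.} Take $\chi_0\in C_c^\infty(\ell+4\delta,L+\frac12)$ equal to $1$ on $[\ell+5\delta,L]$. Write $u_b=u_1+u_2$ with $u_1=\chi_0(D_t)u$. Since $(\chi-\chi_0)(A(t))=0$ on $I$, we have $\|u_2(t)\|_2\lesssim\dd(t)$ on $I$. By Lemma \ref{calc}(a),
$$\frac12\frac d{dt}\|u_b\|_2^2=\im\big[(\cC_\chi w,u_b)+(\cC_\chi u_2,u_b)+(\cC_\chi u_1,u_2)+(\cC_\chi u_1,u_1)\big].$$
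Let $k$ be the kernel of $\chi$. By \eqref{speed} and \eqref{ub},
$$\|w(t-s)u_b(t)\|_2\lesssim\langle s\rangle\dd(t)+\sum_{j\le K}\mathsf w_j(t-s).$$
So, by \eqref{comm}, the first three terms are bounded on $I$ by
$$C\dd(t)\int|sk(s)|\Big(\langle s\rangle\dd(t)+\sum_{j\le K}\mathsf w_j(t-s)+\|u_2(t-s)\|_2\Big)ds+C\dd(t)^2 .$$
The integral is controlled, by \eqref{wj}. These terms therefore have $L^1(I)$ norm $O(\|\dd\|_{L^2(I)})=o(1)$.

The last term $g=(\cC_\chi u_1,u_1)$ is $O(\dd)$. The frequencies of $\cC_\chi u_1=(1-\chi)(D_t)(nu_1)$ are at a positive distance from those of $u_1$. So $g$ has no frequencies near zero, and $g=\p_t(k_1*g)$ for a fixed $k_1\in L^1(\R)$. Since $k_1*g\to0$ at $+\infty$, the integral of $g$ over any subinterval of $I$ is $o(1)$.

Thus $\|u_b\|_2^2$ has oscillation $o(1)$ on $I$. By Proposition \ref{seq}(c) and \eqref{eig}, it equals $4\sum_{j\le K}\sqrt{\lambda_j(t)}+o(1)$ there.
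\end{proof}

\subsection{Proof of Theorem \ref{T1}}
Let $\lambda^*$ be the largest element of the compact set $\Omega$ in the lexicographic order. It is obtained by maximizing $\lambda_1$, then $\lambda_2$, and so on. By \eqref{eig}, $\lambda_j^*\to0$ as $j\to\infty$. We prove by induction that $\lambda_j(t)\to\lambda_j^*$ for all $j$.

Suppose this holds for $j\le K_0$, starting with $K_0=0$. By maximality, $\limsup_t\lambda_{K_0+1}(t)=\lambda^*_{K_0+1}$. If this number is zero, we are done. Otherwise let $K$ be the last index with $\lambda_K^*=\lambda^*_{K_0+1}$. Then
\begin{equation}\label{limsup}
\limsup_{t\to\infty}\lambda_j(t)\le\lambda_j^*\qquad(j\le K).
\end{equation}
Take $t_k\to\infty$ with $\lambda(t_k)\to\lambda^*$. Let $s_k\ge t_k$ be any times such that \eqref{boot} holds on $[t_k,s_k]$. Proposition \ref{almost} gives
$$\sum_{j\le K}\sqrt{\lambda_j(s_k)}\to\sum_{j\le K}\sqrt{\lambda_j^*}.$$
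With \eqref{limsup}, this forces $\lambda_j(s_k)\to\lambda_j^*$ for every $j\le K$. By maximality again, $\limsup_k\lambda_{K+1}(s_k)\le\lambda_{K+1}^*$. Hence the inequalities \eqref{boot} are strict at $s_k$ for large $k$, and $s_k$ cannot be an exit time. So \eqref{boot} holds on $[t_k,\infty)$ for large $k$. The times $s_k\geq t_k$ are then arbitrary, and $\lambda_j(t)\to\lambda_j^*$ for $j\le K$. This closes the induction.

Let $\kappa_j=\sqrt{\lambda_j^*}$ for those $j$ with $\lambda_j^*>0$. Step 1 above defines $x_j(t)$ for large $t$, with $\dot x_j\to0$ and $|x_i-x_j|\to\infty$. Let $\theta_j(t)$ be a continuous argument of
$$c_j(t)=\int u(t,x)Q_{\kappa_j}(x-x_j(t))\,dx .$$
By Proposition \ref{seq}, $|c_j|\to4\kappa_j$. By the equation, $\dot c_j=i\kappa_j^2c_j+o(1)$. So $\dot\theta_j\to\kappa_j^2$, which proves (ii). We extend $x_j$ and $\theta_j$ to $[0,\infty)$ as $C^1$ functions.

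Along any sequence of times, the solitons of Proposition \ref{seq} now have the parameters $\kappa_j$. Their centers are $x_j(t_k)+o(1)$ and their phases are $\theta_j(t_k)+o(1)$. Since $\|f\|_\infty^3\lesssim\|f\|_4^2\|f'\|_2$ and $\sum_j\|Q_{\kappa_j}\|_\infty<\infty$, statement (i) follows. Finally, $Q_\kappa$ has energy $-\frac43\kappa^3$, so Proposition \ref{seq} gives
$$E(0)\ge\lim_{t\to\infty}E(t)\ge-\frac43\sum_j\kappa_j^3\ge-\frac{M}3\kappa_1^2 ,$$
where $\kappa_1=0$ if there is no soliton. This proves the last assertion.\qed

\section{\textbf{Soliton Resolution in the Three-Dimensional Case}}\label{S5}

Here $d=3$. For $\chi\in C_c^\infty(\R)$, the function $r=(1-\chi)(D_t)u$ is bounded in $H^1$. For $t>0$ it solves
\begin{equation}\label{req}
ir_t+\Delta r+Vr=F,\qquad F=(V-n)r-\cC_\chi u,\qquad\|F(t)\|_{6/5}\lesssim\dd(t).
\end{equation}
The endpoint Strichartz estimate \cite{KT} gives
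\begin{equation}\label{str}
\|r\|_{L^2(I;L^6)}\le C_S\|Vr\|_{L^2(I;L^{6/5})}+C ,
\end{equation}
where $C_S$ is an absolute constant.

\subsection{A scattering criterion}

\begin{lemma}\label{scat}
If $r\in L^2((0,\infty);L^6)$, then $e^{-it\Delta}r(t)$ converges in $H^1$ as $t\to+\infty$.
\end{lemma}

\begin{proof}
Since $V$ is bounded in $L^{3/2}$, both $Vr$ and $F$ lie in $L^2((0,\infty);L^{6/5})$. This gives convergence in $L^2$. It remains to show that no energy escapes to high spatial frequencies.

Let $\varphi\in C_c^\infty$ equal $1$ near $0$, let $k_\Lambda$ be the kernel of $\varphi(\cdot/\Lambda)$, and put $r_\Lambda=u-k_\Lambda*u$. For large $\Lambda$ we have $r_\Lambda=r-k_\Lambda*r$. So $r_\Lambda$ is bounded in $L^2((0,\infty);L^6)$, uniformly in $\Lambda$. It solves $(i\p_t+A)r_\Lambda=F_\Lambda$, where
$$F_\Lambda(t)=-\int k_\Lambda(t-t')\big(n(t)-n(t')\big)u(t')\,dt' .$$
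By \eqref{slow}, $\|F_\Lambda\|_{6/5}\lesssim\dd/\Lambda$. Since $\int(|k_\Lambda|+|sk_\Lambda'|)ds$ does not depend on $\Lambda$, also $\|\p_tF_\Lambda\|_{6/5}\lesssim\dd$. The energy identity, justified by approximation as in Lemma \ref{cauchy}, reads
$$\frac d{dt}\Big[\int\big(|\nabla r_\Lambda|^2-n|r_\Lambda|^2\big)+2\re(F_\Lambda,r_\Lambda)\Big]=-\int n_t|r_\Lambda|^2+2\re(\p_tF_\Lambda,r_\Lambda).$$
The right side is $O(\dd\,\|r_\Lambda\|_6)$. As $\Lambda\to\infty$, we have $r_\Lambda\to0$ in $L^2\cap L^4$ uniformly in $t$, and $r_\Lambda(T)\to0$ in $H^1$ for each fixed $T$. Therefore
$$\limsup_{\Lambda\to\infty}\ \sup_{t\ge T}\|r_\Lambda(t)\|_{H^1}^2\lesssim\|\dd\|_{L^2(T,\infty)} ,$$
which tends to zero as $T\to\infty$.

Finally, $r-r_\Lambda=h(D_t)u$ with $h\in C_c^\infty$. This function is bounded in $H^{3/2}$, because $\Delta h(D_t)u=D_th(D_t)u-h(D_t)(nu)$ and $nu$ is bounded in $L^{3/2}\subset H^{-1/2}$. So the $H^1$ norm of $r(t)$ on $\{|\xi|>R\}$ is small for large $R$ and $t$. The convergence thus holds in $H^1$.
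\end{proof}

\subsection{The radial case: proof of Theorem \ref{T2}}
The embedding $H^1_{\rm rad}\subset L^4$ is compact. So the set $\Omega$ of $L^4$ limit points of $u(t)$ as $t\to+\infty$ is compact and connected. By Proposition \ref{seq}, each of its elements is zero or a radial bound state. By \eqref{range}, either $\Omega=\{0\}$ or $0\notin\Omega$.

\smallskip
\noindent\textbf{Case 1: $\Omega=\{0\}$.} Then $V(t)\to0$ in $L^2$, and hence in $L^{3/2}$. By \eqref{str} with $\chi=0$, we get $u\in L^2((0,\infty);L^6)$. Lemma \ref{scat} proves the theorem with $Q=0$.

\smallskip
\noindent\textbf{Case 2: $0\notin\Omega$.} By uniqueness for the radial ODE, each $Q\in\Omega$ has the form $e^{i\theta}q_\omega$, where $q_\omega(x)=\sqrt\omega\,q(\sqrt\omega x)$ and $q$ is a real radial bound state of frequency $1$ with $q(0)>0$. There is exactly one such $q$ for each number of zeros, by Kwong \cite{Kw} and Tang \cite{Ta}. So there are only countably many. The identity $Q=(\omega-\Delta)^{-1}|Q|^2Q$ and \eqref{range} show that $\omega$ and $|q|$ depend continuously on $Q\in\Omega$. As $\Omega$ is connected, $q$ is the same for all its elements.

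For large $t$ define the continuous function $\omega(t)$ by $\|q_{\omega(t)}\|_4=\|u(t)\|_4$. Then
$$\inf_\theta\|u(t)-e^{i\theta}q_{\omega(t)}\|_4+\|n(t)-q_{\omega(t)}^2\|_2+\|V(t)-q^2_{\omega(t)}\|_{3/2}\to0 .$$
Let $\omega_*$ be a limit point of $\omega(t)$. Choose a finite union $\mathcal A$ of annuli $\{|x|\in J\}$, with $J\subset(0,\infty)$ compact, on which $q_{\omega_*}$ does not vanish and outside which $q_{\omega_*}^2$ has $L^{3/2}$ norm less than $1/(4C_S)$. The number $\omega_*$ is an isolated eigenvalue of $\Delta+q_{\omega_*}^2$, and the spectrum of $\Delta+q_\omega^2$ scales with $\omega$. Hence we can fix $0<\delta<\omega_*/10$ and $c_0>0$ such that, whenever $t$ is large and $|\omega(t)-\omega_*|\le\delta/2$,
\begin{itemize}
\item $|x|\,|q_{\omega(t)}|\ge2c_0$ on $\mathcal A$, and $\|V(t)\|_{L^{3/2}(\R^3\setminus\mathcal A)}\le1/(2C_S)$;
\item $A(t)$ has no spectrum in $\{\delta\le|\tau-\omega_*|\le9\delta\}$.
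\end{itemize}

Suppose that $|\omega(t)-\omega_*|\le\delta/2$ on $I$, with $\min I$ large. On each $J$ we apply Proposition \ref{obs} with $y=|x|$, $\psi=yu$, $\nu=V$, $\varrho=y^2$ and $\omega=\omega_*$. The functions \eqref{H1} are controlled, by \eqref{slow} and Lemma \ref{calc}(b),(c). Condition \eqref{H2} follows as in Step 2 of Proposition \ref{almost}, because $q$ is real. Thus $r=(1-\chi_2)(D_t)u$ is controlled in $L^2(\mathcal A)$. Since
$$\|Vr\|_{6/5}\le\frac1{2C_S}\|r\|_6+\|V\|_3\|r\|_{L^2(\mathcal A)},$$
\eqref{str} gives $\|r\|_{L^2(I;L^6)}\lesssim1$.

By \eqref{req}, $|\frac d{dt}\|r\|_2^2|\lesssim\dd\,\|r\|_6$. So $\|r\|_2^2$ has oscillation $o(1)$ on $I$ as $\min I\to\infty$. On the other hand, Proposition \ref{seq}(a),(c) gives
$$\|r(t)\|_2^2=M-\omega(t)^{-1/2}\|q\|_2^2+o(1)\qquad(t\in I).$$
Hence $\omega(t)$ has oscillation $o(1)$ on $I$. Starting at late times where $\omega(t)$ is close to $\omega_*$, we see that it never leaves $[\omega_*-\delta/2,\omega_*+\delta/2]$, and that it converges to $\omega_*$.

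Consequently $r\in L^2((0,\infty);L^6)$, and Lemma \ref{scat} gives $r(t)-e^{it\Delta}u_+\to0$ in $H^1$ for some $u_+\in H^1$. Let $Q=q_{\omega_*}$, and let $\theta(t)$ be a continuous argument of $(u(t),Q)$ for large $t$. By Proposition \ref{seq}(c), $\chi_2(D_t)u(t)-e^{i\theta(t)}Q\to0$ in $H^1$. The equation gives $\dot\theta\to\omega_*$, as in Section \ref{S4}.\qed

\subsection{The general case: proof of Theorem \ref{T3}}
Let $a=\sqrt V$, which is bounded in $L^2\cap L^6$. By \eqref{slow} and interpolation,
\begin{equation}\label{aslow}
\|a(t+s)-a(t)\|_p\to0\quad(t\to+\infty),\qquad\text{locally uniformly in $s$, for }2<p<6 .
\end{equation}
Let $R(\tau)=(\tau-i0-\Delta)^{-1}$. Its kernel is bounded by $(4\pi|x-y|)^{-1}$, so $\|fR(\tau)g\|_{L^2\to L^2}\lesssim\|f\|_3\|g\|_3$.

\begin{lemma}\label{static}
There is $L>0$ such that, for every $\delta>0$ and with $Z=(-\delta,L)$,
\begin{equation}\label{inv}
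\big\|(1-a(t)R(\tau)a(t))^{-1}\big\|_{L^2\to L^2}\le C\qquad\text{for all large $t$ and all }\tau\notin Z .
\end{equation}
Under the additional hypothesis of Theorem \ref{T3}, \eqref{inv} holds with $Z=(\delta,L)$ for all small $\delta>0$.
\end{lemma}

\begin{proof}
The bound $\|R(\tau)\|_{L^{4/3}\to L^4}\lesssim|\tau|^{-1/4}$ of \cite{KRS} settles $|\tau|\ge L$, for $L$ large. If the lemma failed, the inverses would not exist or would be unbounded along some $t_k\to\infty$ and $\tau_k\to\tau$. Here $\tau<0$ in the first case and $\tau\le0$ in the second. By Proposition \ref{seq}, along a subsequence,
$$a(t_k)-\sum_j|Q^j|(\cdot-y_k^j)\to0\quad\text{in }L^3 .$$
Truncate each $|Q^j|$ to a large ball, at the cost of a small error in $L^3$. The operator then becomes a finite block matrix. The off-diagonal blocks tend to zero, because the balls move apart. The diagonal blocks converge, up to translation, to the truncations of $|Q^j|R(\tau)|Q^j|$.

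So it suffices to know that each $1-|Q^j|R(\tau)|Q^j|$ is invertible. For $\tau<0$ this is the theorem of Agmon and Kato for the real, exponentially decaying potential $|Q^j|^2$ \cite[Theorems XIII.33 and XIII.58]{RS}. For $\tau=0$, a nonzero element $g$ of the kernel would give a nonzero solution $f=R(0)|Q^j|g\in L^6$ of $\Delta f+|Q^j|^2f=0$. This is excluded by the additional hypothesis, and the Fredholm alternative applies.
\end{proof}

\begin{proposition}\label{lap}
Assume \eqref{inv}, and let $\chi\in C_c^\infty(\R)$ equal $1$ near $\overline Z$. Then $r=(1-\chi)(D_t)u$ belongs to $L^2((0,\infty);L^6)$.
\end{proposition}

\begin{proof}
Choose $\chi_0\in C_c^\infty$ equal to $1$ on $Z$, with $\chi=1$ near $\supp\chi_0$. Write $\|\cdot\|$ for the norm of $L^2(\R\times\R^3)$, and define
$$\mathcal Kg(t)=i\,a(t)\int_{-\infty}^te^{i(t-t')\Delta}a(t')g(t')\,dt' .$$

\smallskip
\noindent\textbf{Step 1.} We claim that, if $T$ is large and $g\in L^2$ is supported in $t\ge T$, then
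\begin{equation}\label{bs}
\|g\|\lesssim\|(1-\mathcal K)g\|+\|\chi_0(D_t)g\| ,
\end{equation}
with a constant independent of $T$.

The dispersive estimate gives $\|f_1e^{is\Delta}f_2\|_{L^2\to L^2}\lesssim|s|^{-3/p}\|f_1\|_p\|f_2\|_p$ for $p\ge2$. Taking $p=4$ and $p=5/2$, we see that the kernel of $\mathcal K$ is bounded by a multiple of $\Gamma(t-t')$, where
$$\Gamma(s)=\min\{|s|^{-3/4},|s|^{-6/5}\}\in L^1(\R).$$
Let $\mathcal K_{t_0}$ be the same operator with $a$ frozen at $t_0$. It is a convolution in time, with symbol $a(t_0)R(\tau)a(t_0)$. By \eqref{inv} and Plancherel's theorem, \eqref{bs} holds for $\mathcal K_{t_0}$ and all $g\in L^2$ when $t_0$ is large.

Take $\zeta\in C_c^\infty(-1,1)$ with $\|\zeta\|_2=1$, and put $\zeta_{t_0}(t)=\mu^{1/2}\zeta(\mu(t-t_0))$. Apply the frozen estimate to $\zeta_{t_0}g$ and take the $L^2(dt_0)$ norm. Only $t_0\ge T-1/\mu$ occurs, and the left side becomes $\|g\|$. We have
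$$\|\zeta_{t_0}(t)-\zeta_{t_0}(t-s)\|_{L^2(dt_0)}\lesssim\min\{1,\mu|s|\}.$$
Minkowski's and Young's inequalities then give
$$\Big(\int\|\zeta_{t_0}\mathcal Kg-\mathcal K_{t_0}(\zeta_{t_0}g)\|^2dt_0\Big)^{1/2}\lesssim\|g\|\int\Gamma(s)\big(\min\{1,\mu|s|\}+\varepsilon_{T,\mu}(s)\big)ds .$$
Here $\varepsilon_{T,\mu}(s)$ bounds the differences between $a(t'+s)$, $a(t')$ and $a(t_0)$ in $L^4\cap L^{5/2}$, for $t'\ge T$ and $|t'-t_0|\le1/\mu$. It is uniformly bounded, and by \eqref{aslow} it tends to zero as $T\to\infty$ for fixed $s$ and $\mu$. The commutator of $\zeta_{t_0}$ with $\chi_0(D_t)$ contributes $O(\mu)\|g\|$. Choosing $\mu$ small and then $T$ large, we absorb these errors and obtain \eqref{bs}.

\smallskip
\noindent\textbf{Step 2.} Let $I=[T,T']$ and $g=a\,\mathbf 1_Ir$. By \eqref{req} and Duhamel's formula, for $t\in I$,
$$(1-\mathcal K)g(t)=a(t)\Big(e^{i(t-T)\Delta}r(T)-i\int_T^te^{i(t-t')\Delta}F(t')\,dt'\Big).$$
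For $t<T$ the left side vanishes. For $t>T'$ it equals $a(t)e^{i(t-T')\Delta}f$, where $f$ is the value at $T'$ of the expression in parentheses minus $r(T')$. In particular $\|f\|_2\lesssim1$. Since $a$ is bounded in $L^3$, the Strichartz estimates give $\|(1-\mathcal K)g\|\lesssim1$.

Next, with $k_0$ the kernel of $\chi_0$,
$$\chi_0(D_t)g=a\,\chi_0(D_t)(\mathbf 1_Ir)+\int k_0(s)\big(a(t-s)-a(t)\big)(\mathbf 1_Ir)(t-s)\,ds .$$
Because $\chi_0(D_t)r=0$, the first term is $O(\langle\dist(t,\p I)\rangle^{-1})$ in $L^2(\R^3)$. By \eqref{aslow} with $p=3$, the second has norm $o(1)\|r\|_{L^2(I;L^6)}$ as $T\to\infty$. Now \eqref{str}, the bound $\|Vr\|_{6/5}\le\|a\|_3\|ar\|_2$, and \eqref{bs} yield
$$\|r\|_{L^2(I;L^6)}\lesssim1+\|g\|\lesssim1+o(1)\|r\|_{L^2(I;L^6)} .$$
We fix $T$ large and let $T'\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
By \eqref{range}, all the frequencies that occur in Proposition \ref{seq} lie in an interval $[\omega_-,\omega_+]\subset(0,\infty)$. We may assume $L>\omega_+$. Fix $\chi_b\in C_c^\infty(0,\infty)$ equal to $1$ on $[\omega_-,\omega_+]$, and let $w=(1-\chi_b)(D_t)u$. By Proposition \ref{seq}(c), $u(t_k)-w(t_k)$ is the sum of the solitons up to $o(1)$ in $H^1$. In particular $w(t)\to0$ in $L^4$. The statement on $n$ is Proposition \ref{seq}(b). It remains to show that $e^{-it\Delta}w(t)$ converges in $\dot H^1$. Its limit $u_+$ will lie in $H^1$, since $w$ is bounded in $L^2$.

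Let $\varphi\in C_c^\infty(-3,3)$ equal $1$ on $[-2,2]$. For small $\delta>0$ choose $\tilde\chi\in C_c^\infty(0,\infty)$ such that $\chi=\varphi(\cdot/\delta)+\tilde\chi$ equals $1$ near $[-\delta,L]$. Then
$$w=r+(\tilde\chi-\chi_b)(D_t)u+h,\qquad r=(1-\chi)(D_t)u,\qquad h=\varphi(D_t/\delta)u .$$
By Lemma \ref{static}, Proposition \ref{lap} and Lemma \ref{scat}, $e^{-it\Delta}r(t)$ converges in $H^1$. The second term tends to zero in $H^1$ by Proposition \ref{seq}(c), because $\tilde\chi=\chi_b$ on $[\omega_-,\omega_+]$.

For the third term, $h=\varphi(D_t/\delta)w$ tends to zero in $L^4$. Also $\|D_th\|_2\lesssim\delta$ and $\|h\|_2\lesssim1$, with constants independent of $\delta$. By Lemma \ref{calc}(a),
$$\|\nabla h\|_2^2=\int n|h|^2-(D_th,h)-(\cC_{\varphi(\cdot/\delta)}u,h)\le C\delta+o(1)\qquad(t\to+\infty).$$
Since $\delta$ is arbitrary, $e^{-it\Delta}w(t)$ satisfies the Cauchy criterion in $\dot H^1$.

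Under the additional hypothesis we use $Z=(\delta,L)$ with $\delta<\omega_-$. Then $\chi$ can be taken in $C_c^\infty(0,\infty)$. The term $h$ is absent, and the convergence holds in $H^1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{B} B. Bid\'egaray, {\it On the Cauchy problem for some systems occurring in nonlinear optics}, Adv. Differential Equations {\bf 3} (1998), 473--496.

\bibitem{BJM} M. Borghese, R. Jenkins and K. McLaughlin, {\it Long time asymptotic behavior of the focusing nonlinear Schr\"odinger equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 35} (2018), 887--920.

\bibitem{BRS} N. Burq, G. Raugel and W. Schlag, {\it Long time dynamics for damped Klein-Gordon equations}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 50} (2017), 1447--1498.

\bibitem{BRS2} N. Burq, G. Raugel and W. Schlag, {\it Long time dynamics for weakly damped nonlinear Klein-Gordon equations}, arXiv:1801.06735.

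\bibitem{C} T. Cazenave, {\it Semilinear Schr\"odinger equations}, Courant Lecture Notes {\bf 10}, AMS, 2003.

\bibitem{CHS} X. Chen, J. Holmer and S. Shen, {\it A counterexample to fixed-profile soliton resolution for the three-dimensional quintic wave equation}, arXiv:2611.17291.

\bibitem{CL} A. J. Corcho and F. Linares, {\it Well-posedness for the Schr\"odinger-Debye equation}, Contemp. Math. {\bf 362} (2004), 113--131.

\bibitem{CM} A. J. Corcho and C. Matheus, {\it Sharp bilinear estimates and well-posedness for the 1-D Schr\"odinger-Debye system}, Differential Integral Equations {\bf 22} (2009), 357--391.

\bibitem{COS} A. J. Corcho, F. Oliveira and J. D. Silva, {\it Local and global well-posedness for the critical Schr\"odinger-Debye system}, Proc. Amer. Math. Soc. {\bf 141} (2013), 3485--3499.

\bibitem{CS} A. J. Corcho and J. D. Silva, {\it On the unboundedness of higher regularity Sobolev norms of solutions for the critical Schr\"odinger-Debye system with vanishing relaxation delay}, arXiv:1510.02434.

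\bibitem{CO} S. Correia and F. Oliveira, {\it Scattering theory for the Schr\"odinger-Debye system}, arXiv:1709.03847.

\bibitem{CMY} R. C\^ote, Y. Martel and X. Yuan, {\it Long-time asymptotics of the one-dimensional damped nonlinear Klein-Gordon equation}, Arch. Ration. Mech. Anal. {\bf 239} (2021), 1837--1874.

\bibitem{DKM} T. Duyckaerts, C. Kenig and F. Merle, {\it Classification of radial solutions of the focusing, energy-critical wave equation}, Camb. J. Math. {\bf 1} (2013), 75--144.

\bibitem{F} E. Feireisl, {\it Finite energy travelling waves for nonlinear damped wave equations}, Quart. Appl. Math. {\bf 56} (1998), 55--70.

\bibitem{HK} T. Hmidi and S. Keraani, {\it Blowup theory for the critical nonlinear Schr\"odinger equations revisited}, Int. Math. Res. Not. (2005), 2815--2828.

\bibitem{IJ} A. Ionescu and D. Jerison, {\it On the absence of positive eigenvalues of Schr\"odinger operators with rough potentials}, Geom. Funct. Anal. {\bf 13} (2003), 1029--1081.

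\bibitem{JK} D. Jerison and C. Kenig, {\it Unique continuation and absence of positive eigenvalues for Schr\"odinger operators}, Ann. of Math. {\bf 121} (1985), 463--494.

\bibitem{J} Q. Jia, {\it Scattering for the focusing $H^{1/2}$-critical nonlinear Schr\"odinger equation with large data}, arXiv:2608.20072.

\bibitem{KT} M. Keel and T. Tao, {\it Endpoint Strichartz estimates}, Amer. J. Math. {\bf 120} (1998), 955--980.

\bibitem{KRS} C. Kenig, A. Ruiz and C. Sogge, {\it Uniform Sobolev inequalities and unique continuation for second order constant coefficient differential operators}, Duke Math. J. {\bf 55} (1987), 329--347.

\bibitem{KK} A. I. Komech and A. A. Komech, {\it Global attractor for a nonlinear oscillator coupled to the Klein-Gordon field}, Arch. Ration. Mech. Anal. {\bf 185} (2007), 105--142.

\bibitem{Kw} M. K. Kwong, {\it Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$}, Arch. Ration. Mech. Anal. {\bf 105} (1989), 243--266.

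\bibitem{RS} M. Reed and B. Simon, {\it Methods of modern mathematical physics}, vols. II--IV, Academic Press, 1975--1979.

\bibitem{RoS} I. Rodnianski and W. Schlag, {\it Time decay for solutions of Schr\"odinger equations with rough and time-dependent potentials}, Invent. Math. {\bf 155} (2004), 451--513.

\bibitem{Ta} M. Tang, {\it Uniqueness of bound states to $\Delta u-u+|u|^{p-1}u=0$ in $\R^n$, $n\ge3$}, arXiv:2409.06915.

\bibitem{T1} T. Tao, {\it On the asymptotic behavior of large radial data for a focusing non-linear Schr\"odinger equation}, Dyn. Partial Differ. Equ. {\bf 1} (2004), 1--48.

\bibitem{T2} T. Tao, {\it A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations}, Dyn. Partial Differ. Equ. {\bf 4} (2007), 1--53.

\end{thebibliography}
\end{document}
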